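# Uniqueness of the positive trace on K-theoretic Coulomb branches and skein algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gaiotto and Teschner's Schur quantization predicts that a quantized K-theoretic Coulomb branch has exactly one positive twisted trace, up to scale. They also ask for a proof of this uniqueness for skein algebras. We prove existence and uniqueness for the Coulomb branch of every pair $(G,N)$, and for the Kauffman bracket skein algebra of every closed surface of genus at least two.

## 1. Introduction

Let $\rho$ be an antilinear automorphism of a complex algebra $A$. A linear functional $\tau$ is *nonnegative* if $\tau(\rho(a)a)\ge0$ for all $a$. It is a *positive trace* if the inequality is strict for $a\neq0$. For nonnegative $\tau$ the form $\langle a,b\rangle_\tau=\tau(\rho(a)b)$ is Hermitian. This gives $\tau\circ\rho=\bar\tau$, and then the twisted trace identity
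$$\tau(ab)=\tau(\rho^2(b)a).\tag{1}$$

Gaiotto and Teschner [GT, §1.1] conjecture that the Schur index of a four-dimensional $\mathcal N=2$ theory is a positive trace on its quantized K-theoretic Coulomb branch. It is expected to be the only one ([GT, §1.1], [KV, §1]). In [GT, §1.3] they single out uniqueness for skein algebras, where it makes the quantization of complex Chern–Simons theory canonical.

**Previous results.** To my knowledge, uniqueness has been proved only in rank one.

- Klyuev [K2] proved it for generalized $q$-Weyl algebras, the case $G=\mathbb C^\times$.
- Klyuev and Vulakh [KV] proved it for an algebra containing the Coulomb branches of the pure $SL_2$ and $PGL_2$ theories.

Positivity is checked in many examples in [GT], and the general statement is still listed as a conjecture in [G]. Klyuev [K3] constructs a twisted trace on conical homological Coulomb branches and remarks that the construction extends to K-theory. That paper does not prove positivity or uniqueness.

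**New results.**

**Theorem A.** Let $G$ be a connected complex reductive group and $N$ any finite-dimensional representation. Let $0<q<1$, and let the flavour parameters have modulus one. Then the Schur automorphism $\rho$ in (3) preserves the quantized K-theoretic Coulomb branch $A_q(G,N)$, and the Schur functional $\tau_0$ in (5) is a positive trace. Every nonnegative functional is a nonnegative multiple of $\tau_0$.

There is no genericity or conformality assumption.

**Theorem B.** Let $\Sigma$ be a closed connected oriented surface of genus $g\ge2$, and let $t\in\mathbb R\setminus\{0,\pm1\}$. Let $\rho$ be the antilinear automorphism of the complex Kauffman bracket skein algebra $\mathrm{Sk}_t(\Sigma)$ that fixes every framed link. Then there is exactly one nonnegative functional $\tau$ with $\tau(1)=1$, and it is a positive trace.

By uniqueness, $\tau$ is invariant under the mapping class group. That group therefore acts unitarily on the Hilbert space completion of $\mathrm{Sk}_t(\Sigma)$. More generally, any isomorphism between two algebras in these theorems that intertwines $\rho$ identifies all normalized Schur correlators. We also prove that all these algebras are simple. Skein algebras of punctured surfaces or of higher rank are not treated.

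**Method.** The key idea comes from Klyuev's classification of positive traces on abelian *homological* Coulomb branches [K1]. He forms the generating series of a trace, proves that it is meromorphic, and uses positivity to control it.

In our setting a trace is not determined by its restriction to the commutative subalgebra, and its generating series may diverge. We use positivity on a lattice of shifted compact tori to obtain a meromorphic function anyway. Its ratio to the Schur density is periodic and has no poles, so it is constant. We then show that the remaining part of the trace is nonnegative and degenerate, so it vanishes by simplicity.

## 2. A class of algebras of difference operators

Let $T$ be a complex torus with character lattice $X$. Put $V=\mathrm{Hom}(X,\mathbb R)$, $R=\mathbb C[T]$ and $K=\mathbb C(T)$. Fix $0<q<1$. Write points of $T$ as $x=q^n$ with $n\in V_{\mathbb C}$, and put $x^\chi=q^{\chi(n)}$ for $\chi\in V^*$.

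Let $T_0$ be the compact torus and $T_v=q^vT_0$ for $v\in V$. Integrals over $T_v$ use normalized Haar measure. A nonzero holomorphic function vanishes only on a null subset of $T_v$. For $f$ meromorphic on $V_{\mathbb C}$ put
$$f^{[\lambda]}(n)=f(n+2\lambda),\qquad f^*(n)=\overline{f(-\bar n)}.$$
Then
$$f^*=\overline{f^{[-\lambda]}}\quad\text{on }T_\lambda.\tag{2}$$

Fix the following data.

- A root datum with roots $\Phi\subset X$, Weyl group $W$, and half-sum of positive roots $\varrho$. Put $\Gamma=R^W$.
- A $W$-stable full lattice $Y\subset V$ that contains the coroots and on which the roots take integer values.
- A finite list $y_i=m_ix^{\xi_i}$, with $|m_i|=1$, $\xi_i\in X$ and $\xi_i(Y)\subset\mathbb Z$, such that the multiset $\{y_i^{\pm1}\}$ is $W$-stable.
- A homomorphism $\nu:Y\to\frac12X$.

A *root divisor* is an irreducible component of $\{x^\alpha=q^{2k}\}$, with $\alpha\in\Phi$ and $k\in\mathbb Z$. Write
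$$(z)_k=\prod_{j=0}^{k-1}(1-q^{2j}z),\qquad \theta(z)=(z)_\infty(q^2/z)_\infty,\qquad k_\pm=\max(\pm k,0).$$
Define
$$\Psi=\frac{x^{-\varrho}\prod_{\alpha>0}\theta(x^\alpha)}{\prod_i(q/y_i)_\infty},\qquad 
\omega=\Psi\Psi^*=\frac{\prod_{\alpha\in\Phi}\theta(x^\alpha)}{\prod_i\theta(qy_i)},$$
$$E_\lambda=\prod_i(q/y_i)_{\xi_i(\lambda)_-},\qquad
\Delta_\lambda=\prod_{\alpha(\lambda)>0}\ \prod_{j=0}^{\alpha(\lambda)-1}(1-q^{-2j}x^{-\alpha}).$$
The Schur density $\omega$ is $W$-invariant.

For $\lambda\in Y$ let $D^\lambda$ be the shift operator, so that $D^\lambda f=f^{[\lambda]}D^\lambda$. Put
$$r_\lambda=x^{\nu(\lambda)}E_\lambda D^\lambda,\qquad B=\bigoplus_\lambda Rr_\lambda,\qquad \mathcal D=\bigoplus_\lambda Kr_\lambda.$$
These are algebras, since $E_{\lambda+\mu}$ divides $E_\lambda E_\mu^{[\lambda]}$. We write $a=\sum a_\lambda r_\lambda$.

Extend $*$ to an antilinear automorphism of difference operators by $(D^\lambda)^*=D^{-\lambda}$, and set
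$$\rho(a)=\Psi^{-1}a^*\Psi.\tag{3}$$
This is the automorphism attached to the half-index $\Psi$ by the spherical-vector condition of [GT], in our normalization. Nothing below changes if $\Psi$ is multiplied by $x^\zeta$ with $\zeta\in(V^*)^W$.

Let $\doteq$ denote equality up to a unit of $R$. The identity $\theta(q^2z)=-z^{-1}\theta(z)$ and cancellation of factors give $\rho(r_\lambda)\doteq r_{-\lambda}$. Thus $\rho$ is an automorphism of $B$ and of $\mathcal D$. Put $Q_\lambda=\rho(r_\lambda)r_\lambda$ and
$$\Psi_\lambda=x^{\nu(\lambda)}E_\lambda\Psi=\frac{x^{\nu(\lambda)-\varrho}\prod_{\alpha>0}\theta(x^\alpha)}{\prod_i(q^{1+2\xi_i(\lambda)_-}/y_i)_\infty}.$$
Directly from (3),
$$Q_\lambda\omega=\Psi_\lambda^*\Psi_\lambda^{[-\lambda]},\qquad 
Q_\lambda\doteq\prod_i(qy_i)_{\xi_i(\lambda)_-}(q/y_i)_{\xi_i(\lambda)_+}.\tag{4}$$

Assume that the action of $W$ on $K$ extends to an action on the algebra $\mathcal D$ that preserves $B$ and commutes with $\rho$. Necessarily $w(Rr_\lambda)=Rr_{w\lambda}$. Call an algebra $A$ with $\rho(A)=A$ *admissible* if the following hold.

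- **(A1)** $B^W\subset A\subset\mathcal D^W$.
- **(A2)** For $a\in A$, all poles of the $a_\lambda$ are simple and lie on root divisors.
- **(A3)** For each dominant regular $\lambda\in Y$, some $a\in A$ has $a_\lambda=1/\Delta_\lambda$.

**Theorem C.** An admissible algebra $A$ is simple. The functional
$$\tau_0(a)=\int_{T_0}a_0\,\omega\tag{5}$$
is a positive trace, and every nonnegative functional on $A$ is a nonnegative multiple of $\tau_0$.

Sections 3 and 4 prove Theorem C. Sections 5–7 verify admissibility for Theorems A and B.

## 3. Positivity and simplicity

**Lemma 1.** For $a\in A$,
$$\tau_0(\rho(a)a)=\sum_\lambda\int_{T_{-\lambda}}|a_\lambda\Psi_\lambda|^2.\tag{6}$$
In particular $\tau_0$ is a positive trace.

*Proof.* By (4),
$$(\rho(a)a)_0\,\omega=\sum_\lambda(a_\lambda\Psi_\lambda)^*(a_\lambda\Psi_\lambda)^{[-\lambda]}.$$
By (A2), the theta functions in $\Psi_\lambda$ cancel all poles of $a_\lambda$. The denominator of $\Psi_\lambda$ has no zero on $T_{-s\lambda}$ for $0\le s\le2$, because $-s\xi_i(\lambda)<1+2\xi_i(\lambda)_-$. So the $\lambda$-th summand is holomorphic near $T_{s\lambda}$ for $0\le s\le1$. Move its contour from $T_0$ to $T_\lambda$ and use (2). ∎

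**Lemma 2.** $A$ is simple.

*Proof.* Let $I$ be a nonzero ideal of $B\rtimes W=\bigoplus Rr_\lambda w$. On each summand we have $bf=\delta(f)b$ for an automorphism $\delta$ of $R$, and distinct summands give distinct automorphisms. If $b\in I$ has several components, a suitable $bf-\delta(f)b$ is nonzero and has fewer. Hence $I$ contains a nonzero $fr_\lambda w$, and so $J=I\cap R\ne0$.

Suppose that $J$ vanishes at $p\in T_v$. By (4), $Q_\lambda(p)\neq0$ whenever $\xi_i(\lambda)\xi_i(v)\le0$ for all $i$. This condition holds on a nonempty open cone. For $f\in J$ we have $\rho(r_\lambda)fr_\lambda=Q_\lambda f^{[-\lambda]}\in J$. So $J$ vanishes at $q^{-2\lambda}p$ for all lattice points $\lambda$ in the cone. These points are Zariski dense, a contradiction.

Thus $B\rtimes W$ is simple, and so is its corner $B^W$. Every nonzero element of $R$ divides a nonzero element of $\Gamma$. Clearing denominators, a nonzero ideal of $A$ therefore meets $B^W$ nontrivially, and so contains $1$. ∎

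## 4. Uniqueness

Let $\tau$ be nonnegative on $A$. Put $\mathrm{Sym}=\sum_{w\in W}w$, and define $\ell(b)=\tau(\mathrm{Sym}\,b)$ for $b\in B$.

Let $\mathcal S\subset T$ be the set of points with nontrivial stabilizer in $W\ltimes q^{2Y}$. It is stable under this group and under $x\mapsto\bar x^{-1}$. It contains the root divisors.

For $\mu\ne0$ let $I_\mu\subset R$ be the ideal generated by all $f-f^{[\mu]}$ with $f\in\Gamma$. Its zero set is $\{x:q^{2\mu}x\in Wx\}\subset\mathcal S$. By (1), $\tau$ kills commutators with $\Gamma$. Since $[f,\mathrm{Sym}(Fr_\mu)]=\mathrm{Sym}((f-f^{[\mu]})Fr_\mu)$, we get
$$\ell(I_\mu r_\mu)=0.\tag{7}$$

### Step 1. Measures on shifted tori

Let $\lambda\in Y$ be regular, and take $0\neq h\in R$ with
$$h^*\in\prod_{w\ne1}I_{w\lambda-\lambda}.\tag{8}$$
For $f\in R$ put $b=\mathrm{Sym}(fhr_\lambda)$. Then
$$\langle b,b\rangle_\tau=\sum_w\ell\big(\rho(fhr_\lambda)\,w(fhr_\lambda)\big).$$
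The terms with $w\ne1$ vanish by (7). Hence
$$0\le\langle b,b\rangle_\tau=\ell(f^*f^{[-\lambda]}P_\lambda),\qquad P_\lambda:=h^*h^{[-\lambda]}Q_\lambda.\tag{9}$$
By (2) and the Herglotz–Bochner theorem, $F\mapsto\ell(FP_\lambda)$ is integration against a finite positive measure on $T_\lambda$. So for each $P\in P_\lambda R$ there is a constant $C$ with
$$|\ell(Px^{-\chi})|\le Cq^{-\chi(\lambda)}\qquad(\chi\in X).\tag{10}$$

Given $p\notin\mathcal S$, we may choose $h$ so that $h^*h^{[-\lambda]}$ does not vanish at $p$. Indeed, we need only that $h^*$ be nonzero at $p$ and at $q^{2\lambda}\bar p^{-1}$, and both points lie outside $\mathcal S$.

### Step 2. The generating series defines a meromorphic function

Consider the formal series
$$u=\sum_{\chi\in X}\ell(x^{-\chi})x^\chi.$$
Let $\Lambda$ be a finite set of regular elements of $Y$. Let $P\ne0$ be divisible by $P_\lambda$ for all $\lambda\in\Lambda$. If $v$ is interior to the convex hull of $\Lambda$, then (10) bounds the $\chi$-th term of $Pu$ on $T_v$ by $Cq^{\delta|\chi|}$. Here $\delta>0$ can be chosen locally uniformly in $v$. Thus $Pu$ converges to a holomorphic function on the union of these $T_v$.

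These domains exhaust $T$. Since $P'(Pu)=P(P'u)$, the quotients $(Pu)/P$ glue to a meromorphic function $U$ on $T$, independent of all choices. Taking constant terms, we find for every $v$ a nonzero $P\in R$ such that $PU$ is holomorphic near $T_v$ and
$$\ell(F)=\int_{T_v}FU\qquad(F\in PR).\tag{11}$$

Put $\phi=U/\omega$. We claim that **$\phi$ is holomorphic at every $p\notin\mathcal S$.** Choose $\Lambda$ whose domain contains $p$, and choose the functions $h$ as at the end of Step 1. By (4) we may take
$$P=P'\prod_i(qy_i)_M(q/y_i)_M$$
with $M$ large and $P'(p)\neq0$. Hence $U\prod_i\theta(qy_i)$ is holomorphic at $p$. The numerator of $\omega$ does not vanish at $p$, which proves the claim.

### Step 3. Periodicity and integrability

Fix a regular $\lambda$ and $a\in A$. Choose $h\ne0$ so divisible that, in addition to (8):

- $h^*\in PR$, with $P$ as in (11) for $v=\lambda$;
- the component of $h^*\rho(r_\lambda)a$ of degree $\mu$ lies in $I_\mu r_\mu$ for $\mu\ne0$, and in $PR$ for $\mu=0$.

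On $T_\lambda$ write $F=f^{[-\lambda]}$, $H=h^{[-\lambda]}$ and $\tilde a=a_\lambda^{[-\lambda]}$. Put
$$d\mathsf m=Q_\lambda U\,dx=|\Psi_\lambda^{[-\lambda]}|^2\phi\,dx.$$
For $b=\mathrm{Sym}(fhr_\lambda)$, equations (7), (9) and (11) give
$$\langle b,b\rangle_\tau=\int|FH|^2d\mathsf m,\qquad \langle b,a\rangle_\tau=\int\overline{FH}\,\tilde a\,d\mathsf m.\tag{12}$$
Here $F$ is an arbitrary trigonometric polynomial. Both $|H|^2d\mathsf m$ and $\bar H\tilde a\,d\mathsf m$ have continuous densities.

The first formula shows that $\phi\ge0$ almost everywhere on $T_\lambda$. By (2), $(\phi^{[\lambda]})^*=\phi$ on $T_\lambda$, hence everywhere. So $\phi^{[\lambda]}=\phi^*$ for every regular $\lambda$. Every element of $Y$ is a difference of two regular elements. Therefore **$\phi$ is $q^{2Y}$-periodic.**

Next, Cauchy–Schwarz and (12) give
$$\Big|\int\overline{FH}\,\tilde a\,d\mathsf m\Big|^2\le\langle a,a\rangle_\tau\int|FH|^2d\mathsf m.$$
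By approximation in $L^2(T_\lambda)$ this holds for all bounded measurable $F$. Take $F=\tilde a/H$ where $|\tilde a/H|\le k$, and $F=0$ elsewhere. Letting $k\to\infty$ gives
$$\int|\tilde a|^2d\mathsf m\le\langle a,a\rangle_\tau<\infty.\tag{13}$$

Now let $\lambda$ be dominant regular and take $a$ from (A3). On $T_{-\lambda}$, the factor $\theta(x^\alpha)$ can vanish only at $x^\alpha=q^{-2j}$ with $j=\alpha(\lambda)/2\in\mathbb Z$. This simple zero is also a zero of $\Delta_\lambda$, since $0\le j<\alpha(\lambda)$. So $|\Psi_\lambda/\Delta_\lambda|$ is bounded below by a positive constant on $T_{-\lambda}$. By (13),
$$\phi\in L^1(T_\lambda)\quad\text{for all dominant regular }\lambda\in Y.\tag{14}$$

### Step 4. The ratio $\phi$ is constant

Suppose that $Z$ is an irreducible component of the polar divisor of $\phi$. By Step 2, $Z\subset\mathcal S$. By Baire's theorem, $Z$ lies in a single set $\{wx=q^{2\mu}x\}$ with $(w,\mu)\neq(1,0)$. Thus $w$ is a reflection, $w\mu=-\mu$, and $Z$ is a coset of a subtorus of codimension one.

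The torus $T_v$ meets $Z$ exactly when $wv=v+2\mu$. In particular $T_{-\mu}$ meets $Z$. By periodicity we may translate $Z$ so that it meets $T_\lambda$ for a dominant regular $\lambda\in-\mu+2Y$.

The intersection $Z\cap T_\lambda$ is a real hypersurface in $T_\lambda$ and is maximally totally real in $Z$. Near a general point of it, $\phi$ is a unit times $(x^\chi-c)^{-k}$, where $x^\chi=c$ defines $Z$ and $k\ge1$. This is not integrable on $T_\lambda$, contrary to (14).

So $\phi$ is holomorphic on the compact complex torus $T/q^{2Y}$. It is therefore a constant $c\ge0$.

### Step 5. The remainder vanishes

Put $c'=c/|W|$ and $\sigma=\tau-c'\tau_0$. By (7) and (11), for every $\mu$, including $\mu=0$, there is a nonzero ideal $J_\mu\subset R$ with $\sigma(\mathrm{Sym}(J_\mu r_\mu))=0$. We show that $\sigma$ is nonnegative, by an approximation argument in the spirit of [EKRS, K1].

Fix $a\in A$. Choose $0\ne h\in\Gamma$ so divisible that
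$$h^{[-\lambda]}\rho(a_\lambda r_\lambda)\,a_\mu r_\mu\in J_{\mu-\lambda}r_{\mu-\lambda}\quad\text{for all }\lambda,\mu.$$
Define $L(b)=hbh^*$. For $k\ge1$, the element $\rho(a)L^k(a)$ is $W$-invariant and lies in $\bigoplus J_\mu r_\mu$. Hence $\langle a,L^ka\rangle_\sigma=0$.

By (1), $L$ is symmetric for the Hermitian form of $\sigma$. So for real $\varepsilon$ the elements $a^{(k)}=(1-\varepsilon L)^ka$ satisfy
$$\langle a,a\rangle_\sigma=\langle a^{(k)},a^{(k)}\rangle_\sigma\ge-c'\langle a^{(k)},a^{(k)}\rangle_{\tau_0}.$$
On $T_{-\lambda}$, the operator $L$ multiplies $a_\lambda$ by $|h|^2$. This function is bounded and almost everywhere positive. For small $\varepsilon>0$, formula (6) and dominated convergence show that the right side tends to zero. Thus $\sigma$ is nonnegative.

The null space of $\sigma$ is a two-sided ideal, by Cauchy–Schwarz and (1). Taking $a=1$ above gives $\sigma(h^*h)=0$ with $h\neq0$, so this ideal is nonzero. By Lemma 2 it is all of $A$, and $\sigma=0$. This proves Theorem C. ∎

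## 5. Two lemmas on residues

The next two lemmas adapt [K3, §2], which follows the residue construction of [GKV]. They also hold when the $m_i$ are treated as coordinates on an extra torus fixed by $W$ and $Y$.

For a root divisor $Z\subset\{x^\alpha=q^{2k}\}$ put $\lambda'=s_\alpha\lambda-k\alpha^\vee$. Then $q^{2\lambda'}p=s_\alpha(q^{2\lambda}p)$ for $p\in Z$. "Regular along $Z$" means regular at a general point of $Z$.

**Lemma 3.** Let $\sum c_\lambda D^\lambda$ have coefficients that are rational on a finite cover of $T$. Suppose that it sends every $f\in\Gamma$ to a function regular along $Z$. Then each $c_\lambda$ has at most a simple pole along $Z$, and $c_\lambda+c_{\lambda'}$ is regular along $Z$.

*Proof.* Enlarge the finite index set so that it is closed under $\lambda\mapsto\lambda'$. At a general $p\in Z$, an equality $wq^{2\lambda}p=q^{2\mu}p$ forces $(w,\mu)=(1,\lambda)$ or $(s_\alpha,\lambda')$.

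Any $W$-invariant holomorphic germ $f$ along the finite set $\bigcup Wq^{2\lambda}p$ can be approximated to any order by elements of $\Gamma$. Ideals in the local ring at $p$ are closed in the adic topology. So $\sum c_\lambda f^{[\lambda]}$ is regular at $p$ for all such germs.

Take $f=1$ near the orbit of $q^{2\lambda}p$ and $f=0$ near the other orbits. This shows that $c_\lambda+c_{\lambda'}$ is regular, and finishes the case $\lambda=\lambda'$.

If $\lambda\ne\lambda'$, that orbit is free. So we may instead prescribe $f^{[\lambda]}=z-1$ near $p$, where $z=q^{-2k}x^\alpha$. Then $f^{[\lambda']}=z^{-1}-1$. It follows that $(z-z^{-1})c_\lambda$ is regular. ∎

Call $a\in\mathcal D^W$ *tame* if it satisfies (A2) and, whenever $a_\lambda$ has a pole along $Z$, we have $\lambda'\ne\lambda$ and $a_{\lambda'}$ also has a pole along $Z$.

Fix a $W$-invariant Euclidean norm on $V$. Call a subspace $A\subset\mathcal D^W$ *full* if the following holds for every dominant $\lambda$. Each $W_\lambda$-invariant element of $\Delta_\lambda^{-1}Rr_\lambda$ is the $\lambda$-component of an element of $A$ supported on $W\lambda\cup\{\mu:|\mu|<|\lambda|\}$.

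**Lemma 4.** If $A\subset A'$ are vector spaces of tame elements and $A$ is full, then $A=A'$. In particular, a full space of tame elements satisfies (A1)–(A3).

*Proof.* Take $a\in A'$ and a dominant $\lambda$ of maximal norm in its support. We have
$$|\lambda'|^2-|\lambda|^2=|\alpha^\vee|^2\,k(k+\alpha(\lambda)).$$
Choose the sign of $\alpha$ so that $\alpha(\lambda)\ge0$. By tameness, a pole of $a_\lambda$ requires $-\alpha(\lambda)<k\le0$. Hence $\Delta_\lambda a_\lambda\in R$. By fullness we can subtract an element of $A$ that removes $W\lambda$ from the support and adds only shorter vectors. This process terminates, so $a\in A$.

For the last statement take $A'=A+B^W$. ∎

## 6. Coulomb branches: proof of Theorem A

Let $T\subset G$ be a maximal torus, $Y$ its cocharacter lattice, and $\nu=0$. Let the $\xi_i$ be the weights of $N$. Let $m_i$ be the flavour parameter of the irreducible summand containing $\xi_i$. The loop rotation parameter is $q^2$. The group $W$ acts by $wr_\lambda=r_{w\lambda}$, and commutes with $\rho$ because $w\Psi=\pm\Psi$.

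First keep the flavours as independent variables, with $m_i^*=m_i^{-1}$. Let $\mathbf A$ be the K-theoretic Braverman–Finkelberg–Nakajima algebra over their Laurent polynomial ring. We use three standard facts ([BFN, §§5–6] and [FT, §8]; for the second, [K3, Appendix A]).

1. Localization embeds $\mathbf A$ in $\mathcal D^W$, with coefficients $a_\lambda$ regular off the root divisors.
2. The embedding factors through the algebra for $N=0$, whose difference operators preserve $\Gamma$.
3. The Schubert filtration gives a basis $M_{\lambda,f}$ over the flavour ring. Here $\lambda$ is dominant and $f$ runs over a basis of $\mathbb C[T]^{W_\lambda}$. The element $M_{\lambda,f}$ has $\lambda$-coefficient $f/\Delta_\lambda$ and is supported on the orbits of dominant $\mu\le\lambda$.

Let $\mathbf A'$ consist of the $a\in\mathcal D^W$ that satisfy (A2) and for which $a_\lambda E_\lambda+a_{\lambda'}E_{\lambda'}$ is regular along each root divisor $Z$. Since the flavours are variables, every $E_\lambda$ is a unit along $Z$. So the elements of $\mathbf A'$ are tame. Facts 1 and 2 and Lemma 3 give $\mathbf A\subset\mathbf A'$. Fact 3 and Lemma 4 give $\mathbf A=\mathbf A'$ and (A1)–(A3).

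We now show that $\rho^{\pm1}$ preserve $\mathbf A'$. They preserve (A2), and $*$ preserves the residue condition. Conjugation by $\Psi$ multiplies the coefficient of $D^\lambda$ by $\Psi^{[\lambda]}/\Psi$, a unit along $Z$. It therefore suffices to check that $\Psi^{[\lambda']}/\Psi^{[\lambda]}=1$ on $Z$.

For the denominator of $\Psi$ this follows from its $W$-invariance. The numerator $\vartheta$ satisfies
$$\vartheta^{[\mu]}/\vartheta=\prod_{\beta>0}(-1)^{\beta(\mu)}q^{-\beta(\mu)^2}x^{-\beta(\mu)\beta}.$$
Put $l=k+\alpha(\lambda)$. We must evaluate this for $\mu=\lambda'-\lambda=-l\alpha^\vee$ at a point with $x^\alpha=q^{2l}$.

The sum $\sum_{\beta>0}\beta(\alpha^\vee)=2\varrho(\alpha^\vee)$ is even. So the sign is $+1$, and $\sum_{\beta>0}\beta(\alpha^\vee)^2=2d$ for an integer $d$. The weight $\sum_{\beta>0}\beta(\alpha^\vee)\beta$ is anti-invariant under $s_\alpha$, so it equals $d\alpha$. The value is $q^{-2dl^2}(q^{2l})^{dl}=1$, as required.

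Finally, specialize the flavours to numbers of modulus one. This commutes with $*$. By fact 3 the specialized basis remains linearly independent in $\mathcal D$, so $A_q(G,N)$ embeds. Stability under $\rho$ and (A1)–(A3) all pass to the specialization. Theorem C now gives Theorem A. ∎

## 7. Skein algebras: proof of Theorem B

Reversing orientation exchanges $t$ and $t^{-1}$, so we may assume $q=t^2<1$. Write $\{z\}=q^{z/2}-q^{-z/2}$ and $[k]=\{2k\}/\{2\}$.

Let $\mathcal G$ be the planar trivalent graph formed by a circle and $g-1$ parallel chords. It has no loops or bridges. Identify $\Sigma$ with the boundary of a regular neighbourhood $\mathcal H$ of $\mathcal G$ in $\mathbb R^3$. Let $\gamma_e$ be the meridian of the edge $e$, and $\beta_F$ the curve around the bounded face $F$.

### 7.1. Generators

The curves $\gamma_e$ and $\beta_F$ generate $\mathrm{Sk}_t(\Sigma)$. We recall Santharoubane's argument [S], to show that it applies at our value of $t$.

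Any two of these curves meet at most once. If $\gamma$ and $\beta$ meet once, the images of $\beta$ under the two Dehn twists along $\gamma$ are linear combinations of $\gamma\beta$ and $\beta\gamma$, since $t^4\ne1$. The curves include Lickorish's generators. So the subalgebra they generate is stable under the mapping class group and contains all nonseparating curves.

An essential separating curve $z$ lies in a four-holed sphere with nonseparating boundary curves. That subsurface contains nonseparating curves $z_1,z_2$ with
$$z_1z_2=t^2z+t^{-2}z'+d,\qquad z_2z_1=t^{-2}z+t^2z'+d,$$
where $d$ is a polynomial in the boundary curves. Since $t^8\ne1$, we can solve for $z$. Simple closed curves generate the skein algebra, so the claim follows.

### 7.2. Difference operators

Take the root datum with one factor $SL_2$ for each edge. Its coordinates are $x_e=q^{n_e}$ and its roots are $\pm2n_e$. Put
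$$Y=\{\lambda:\ \lambda_e\in\tfrac12\mathbb Z,\ \ \lambda_a+\lambda_b+\lambda_c\in\mathbb Z\text{ whenever }a,b,c\text{ meet at a vertex}\}.$$
Each vertex contributes four weights $\xi_i$, all with $m_i=1$. One is $n_a+n_b+n_c$. The others are $\xi_{ab}=n_a+n_b-n_c$, one for each corner $ab$.

The skein module of $\mathcal H$ is a right module over the skein algebra. It has the Jones–Wenzl basis $v_\kappa$, indexed by admissible colourings of $\mathcal G$. Put $n_e=\kappa_e+1$. Then $k_{ab}=(\xi_{ab}-1)/2$ strands pass through the corner $ab$.

We use the standard fusion rules [MV]. The curve $\gamma_e$ acts by $-(x_e+x_e^{-1})$. The curve $\beta_F$ changes each colour on $\partial F$ by $\epsilon_e=\pm1$. An edge contributes $1$ if $\epsilon_e=1$, and $-[\kappa_e]/[\kappa_e+1]$ otherwise. A corner $ab$ with signs $(+,+)$, $(+,-)$, $(-,-)$ contributes, respectively,
$$1,\qquad\frac{[k_{bc}]}{[\kappa_b]},\qquad-\frac{[k_{ab}]\,[\frac12(\kappa_a+\kappa_b+\kappa_c)+1]}{[\kappa_a][\kappa_b]}.$$

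Rescale the basis to $\psi_\kappa=v_\kappa\prod_e\prod_{j=1}^{\kappa_e}\{2j\}$. Encode an action $\psi_\kappa\mapsto\sum c_\lambda(n)\psi_{\kappa+2\lambda}$ by the operator $\sum c_\lambda D^\lambda$. The rules become
$$\beta_F=\sum_\epsilon(-1)^{N_{--}}\frac{\prod_{i:\ \xi_i(\epsilon)=-2}\{\xi_i-1\}}{\prod_{e\subset\partial F}\{2\epsilon_en_e\}}\,D^{\epsilon/2}.\tag{15}$$
Here $\epsilon_e=0$ off $\partial F$, and $N_{--}$ counts the corners of $F$ with signs $(-,-)$.

Colourings with all $k_{ab}$ large give a Zariski dense set of values of the $x_e^{1/2}$. So we obtain an algebra homomorphism from $\mathrm{Sk}_t(\Sigma)$ to difference operators with coefficients rational in the $x_e^{1/2}$. Let $A$ be its image.

### 7.3. The two definitions of $\rho$ agree

The function $\eta(\xi)=q^{-\xi^2/8}/(q^{1-\xi})_\infty$ satisfies $\eta(\xi-2)=\{\xi-1\}\eta(\xi)$. Since $\sum_i\xi_i^2=8\sum_en_e^2$,
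$$\Psi=\prod_eq^{n_e^2-n_e}\theta(q^{2n_e})\ \prod_i\eta(\xi_i).$$
Each factor of the first product changes sign under $n_e\mapsto n_e\pm1$. If $F$ has $L$ corners, it follows that
$$\frac{\Psi(n-\epsilon)}{\Psi(n)}=(-1)^L\,\frac{\prod_{\xi_i(\epsilon)=2}\{\xi_i-1\}}{\prod_{\xi_i(\epsilon)=-2}\{\xi_i+1\}}.$$

Write $L=N_{++}+N_{\rm mix}+N_{--}$ according to the signs at the corners. Exactly $N_{\rm mix}+2N_{--}$ weights have $\xi_i(\epsilon)=-2$, and $\{\xi_i-1\}^*=-\{\xi_i+1\}$. The total sign after applying (3) is therefore $(-1)^{N_{--}+N_{\rm mix}+L}=(-1)^{N_{++}}$. So (3) sends the $\epsilon$-term of (15) to the $(-\epsilon)$-term.

Thus (3) fixes every $\beta_F$ and every $\gamma_e$. It agrees on $A$ with the automorphism in Theorem B.

### 7.4. The Weyl group action

Fix an edge $a$ and a face adjacent to it, possibly the unbounded one. Let $\xi^{a,1},\xi^{a,2}$ be the weights of the two corners of that face at the ends of $a$. Define
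$$\iota_a(S)=\eta(\xi^{a,1})\eta(\xi^{a,2})\,S\,\eta(\xi^{a,1})^{-1}\eta(\xi^{a,2})^{-1}.$$
For each of these two weights $\xi$, a term of (15) is multiplied by $\{\xi+1\}$ if $\xi(\epsilon)=2$, and divided by $\{\xi-1\}$ if $\xi(\epsilon)=-2$.

Consider an end of $a$ with edges $a,b,c$ and chosen corner $ab$. After applying $\iota_a$, the signed numerator factor at this vertex is:

- for the corner $ab$: $-\epsilon_a\epsilon_b\{n_c-\epsilon_an_a-\epsilon_bn_b-1\}$;
- for the corner $ac$: $1$ if $\epsilon_c=1$, and $-\prod_\pm\{n_c-\epsilon_an_a\pm n_b-1\}$ if $\epsilon_c=-1$;
- for the corner $bc$: the previous expression with $a$ and $b$ exchanged.

A face uses both chosen corners or neither. Consequently:

**(i)** $\iota_a(\beta_F)$ is invariant under the substitution $s_a:n_a\mapsto-n_a$, which also reverses shifts in $n_a$.

**(ii)** Its coefficients involve only integer powers of $x_a$.

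Define
$$\nu(\lambda)=\tfrac12\sum_a\big(\xi^{a,1}(\lambda)+\xi^{a,2}(\lambda)\big)n_a.$$
Each factor introduced by $\iota_a$ is odd in $x_a^{1/2}$. So (ii) shows that $\beta_F\in\mathcal D$.

Moreover, $K$ and the $\beta_F$ generate $\mathcal D$. Indeed, each homogeneous component of $\beta_F$ lies in the span of $K\beta_FK$. The vectors $\epsilon/2$ generate $Y$, since their differences include the unit vectors and the face boundaries span the mod $2$ cycle space.

By (i), $\tilde s_a=\iota_a^{-1}s_a\iota_a$ fixes each $\beta_F$, and it acts on $K$ in the usual way. Checking on these generators, the $\tilde s_a$ define a $W$-action on $\mathcal D$ that commutes with $\rho$ and fixes $A$ pointwise.

This action preserves $B$. Up to a monomial in the $x_e^{1/2}$, we have $\iota_a(r_\lambda)=E'_\lambda D^\lambda$, where $E'$ is formed after replacing $\xi^{a,1},\xi^{a,2}$ by their negatives. At each end of $a$ the new weights are $n_c\pm n_a\pm n_b$, so the new list is $s_a$-stable. Thus $\tilde s_a(r_\lambda)$ is a monomial times $r_{s_a\lambda}$. The monomial lies in $K$ because $\tilde s_a$ preserves $\mathcal D$, so it is a unit of $R$.

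### 7.5. Tameness

By (15), the coefficients of the generators with respect to the $r_\lambda$ are regular off the root divisors. The same then holds throughout $A$.

By (i) and (ii), $\iota_a(\beta_F)$ preserves the ring
$$\mathbb C(x_e^{1/2}:e\ne a)[x_a+x_a^{-1}].$$
Indeed, its values on this ring are $s_a$-invariant and have denominator at most $x_a-x_a^{-1}$. Their numerators are anti-invariant, hence divisible by $x_a-x_a^{-1}$.

So Lemma 3 applies to every element of $\iota_a(A)$ along the root divisors of the edge $a$. Each $\xi_i$ involves three distinct edges, so $E'_\lambda$ is a unit along those divisors. Therefore every element of $A$ is tame.

### 7.6. Leading terms

The computation here is of the same kind as those in [L, DS]. Let $C$ be a multicurve in Dehn–Thurston position. Suppose that it meets $\gamma_e$ in $2\lambda_e$ points and has $p_e$ components parallel to $\gamma_e$. Fusion shows that its operator is supported on $\{\mu:|\mu_e|\le\lambda_e\}$. We claim that
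$$C_\lambda\doteq\Delta_\lambda^{-1}\prod_e(x_e+x_e^{-1})^{p_e}.\tag{16}$$

The parallel components give the last product, so assume all $p_e=0$. To find the coefficient of $v_{\kappa+2\lambda}$, insert the Jones–Wenzl projector on all $\kappa_e+2\lambda_e$ strands through each meridian disc. A projector absorbs smaller projectors, kills turnbacks, and absorbs a crossing with a factor $t^{\pm1}$.

Thus twists, and arcs joining different boundary circles of a pair of pants, contribute only monomials. Here a monomial means a nonzero constant times a power of $t$ whose exponent is affine in $\kappa$. One elementary twist along $\gamma_e$ takes one strand around the $\kappa_e$-cable. It contributes a constant times $x_e^{\pm1}$, with the sign determined by the direction of the twist.

It remains to treat $d$ parallel arcs that return to the circle $a$ and separate $b$ from $c$. In this case $d=-\xi_{bc}(\lambda)$, and the other three weights at the vertex are nonnegative on $\lambda$. Each arc hooks around the cable of $k=k_{bc}$ strands, which carries the projector $f_k$.

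The full twist of one strand around this cable has eigenvalues $t^{2k}$ and $t^{-2k-4}$ on the colours $k+1$ and $k-1$. Let $e_k$ be the Temperley–Lieb cup-cap. Then $f_ke_kf_k$ has eigenvalues $0$ and $-[k+1]/[k]$. So, up to framing and mirror image, the hook equals
$$t^{2k}\,\mathrm{id}+t^{-2}\{2k\}\,f_ke_kf_k.$$

The first term leaves a turnback at $a$ and vanishes. The second replaces the arc and one $bc$ strand by an $ab$ strand and an $ac$ strand. Braiding at the projector on $a$ frees these new strands from the other hooks, which now surround $k-1$ strands. By induction, the $d$ arcs contribute a monomial times
$$\prod_{j=0}^{d-1}\{\xi_{bc}-1-2j\}.$$
Up to a monomial, this is the factor of $E_\lambda$ at the vertex.

Passing from $v_\kappa$ to $\psi_\kappa$ divides by $\prod_e\prod_{j=0}^{2\lambda_e-1}\{2n_e+2j\}\doteq\Delta_\lambda$. Since $C_\lambda\in K$, the remaining monomial is a unit of $R$. This proves (16).

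By the Dehn–Thurston classification, every dominant $\lambda\in Y$ occurs. The multicurves with a given $\lambda$ are indexed by an integer twist for each $\lambda_e>0$ and by $p_e\ge0$ for each $\lambda_e=0$. By (16) and the effect of twists, their $\lambda$-coefficients are linearly independent. Multicurves span the skein algebra. Looking at a $\lambda$ of maximal norm in a linear relation shows that $\mathrm{Sk}_t(\Sigma)\to A$ is injective.

Finally, take $C$ with all $p_e=0$. Left and right multiplication by $-\gamma_e$ multiply $C_\lambda$ by
$$x_e+x_e^{-1}\qquad\text{and}\qquad q^{2\lambda_e}x_e+q^{-2\lambda_e}x_e^{-1}.$$
These functions generate $R^{W_\lambda}$, so $A$ is full. By Lemma 4 it is admissible, and Theorem C gives Theorem B. ∎

Explicitly, on a polynomial $f$ in the curves $\gamma_e$, the unique positive trace is proportional to the Schur integral
$$\int_{T_0}f\big((-x_e-x_e^{-1})_e\big)\,\frac{\prod_e\theta(x_e^2)\theta(x_e^{-2})}{\prod_{\text{vertices }abc}\ \prod_{\pm,\pm,\pm}(q\,x_a^{\pm1}x_b^{\pm1}x_c^{\pm1})_\infty}.$$
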